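\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate,hyperref}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\est}{\textsc{Euclidean Steiner Tree}}
\newcommand{\tiling}{\textsc{Equation Tiling}}

\title{Connecting Points in the Plane: The Fine-Grained Complexity of Euclidean Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\est{} asks for a shortest network that connects $n$ given points in the plane. The travelling salesman problem and the rectilinear Steiner tree problem have exact algorithms with roughly $\sqrt n$ in the exponent, but the best exact bound for \est{} has been the $2^{\Oh(n)}$ of Smith [Algorithmica 1992].

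We determine the right exponent and show that it depends on the number $L\le n$ of bits in a coordinate. We give an exact real RAM algorithm with running time $2^{\Oh(\sqrt{nL})}$. We also prove that time $2^{o(\sqrt{nL})}$ is impossible under the Exponential Time Hypothesis (ETH), throughout the range from $L=\Theta(\log n)$ to $L=n$. In particular, for polynomially bounded coordinates the complexity is $2^{\Theta(\sqrt{n\log n})}$, so under ETH the problem is harder than the Euclidean travelling salesman problem.
\end{abstract}

\section{Introduction}

In a letter of 1836, Gauss asked for the shortest railway network joining Bremen, Harburg, Hannover and Braunschweig \cite{history}. The general form of his question is \est: given $n$ points in the plane, called \emph{terminals}, find a shortest connected network that contains them all. The network may branch anywhere. Garey, Graham and Johnson proved that the problem is NP-hard \cite{GGJ}.

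Hard problems in the plane often have algorithms with a square root in the exponent. A shortest tour through $n$ points can be found in time $2^{\Oh(\sqrt n)}$ \cite{TSP}, and a shortest rectilinear Steiner tree in time $2^{\Oh(\sqrt n\log n)}$ \cite{Smith,rect}. Neither bound depends on the size of the coordinates. \est{} has resisted these methods, because the position of a single branching point may depend on every terminal. Smith \cite{Smith} gave an exact algorithm with running time $2^{\Oh(n)}$ and a $(1+\varepsilon)$-approximation with running time $(n/\varepsilon)^{\Oh(\sqrt n)}$. To our knowledge, these are still the best bounds for exact and for high-precision solutions.

\begin{question}
When can \est{} be solved exactly in subexponential time, and what is the right exponent?
\end{question}

We answer the question under the Exponential Time Hypothesis (ETH). By the sparsification lemma \cite{IPZ}, ETH excludes time $2^{o(N)}$ for 3-SAT with at most $N$ variables and $N$ clauses. The answer involves a second parameter. We say that the terminals have \emph{$L$-bit coordinates} if they lie in $\{0,\dots,2^L-1\}^2$. As is usual for Euclidean lengths, our exact algorithm is stated for a real RAM with square roots. We also give a version for Turing machines, so that the upper and lower bounds can be compared in one model.

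\paragraph{Contribution}
Our first result is a lower bound for the whole range of bit lengths.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
There is a constant $c$ with the following property. Let $L(n)$ be a nondecreasing, polynomial-time computable integer function such that $c\log n\le L(n)\le n$ and $L(2n)\le 2L(n)$ for large $n$. Unless ETH fails, no algorithm with running time $2^{o(\sqrt{nL(n)})}$ computes, within additive error $1$, the length of a Steiner minimal tree for at most $n$ terminals with $L(n)$-bit coordinates.
\end{restatable}

Our second result is an algorithm that matches it.

\begin{restatable}{theorem}{thmupper}\label{thm:upper}
A Steiner minimal tree for $n$ terminals with $L$-bit coordinates can be found in time $2^{\Oh(\sqrt{nL}+L)}$ on a real RAM. On a Turing machine, a network whose length is within $2^{-\beta}$ of the optimum can be found in time $2^{\Oh(\sqrt{nL}+L)}\beta^{\Oh(1)}$.
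\end{restatable}

For $L\le n$ the running time is $2^{\Oh(\sqrt{nL})}$, and for $L>n$ Smith's algorithm takes over. Thus the problem is solvable in subexponential time when $L=o(n)$, and under ETH it is not when $L=\Theta(n)$. Theorem~\ref{thm:upper} also improves Smith's approximation. Rounding arbitrary terminals to $\Oh(\log(n/\varepsilon))$ bits gives a $(1+\varepsilon)$-approximation in time $2^{\Oh(\sqrt{n\log(n/\varepsilon)})}$ for every $\varepsilon\ge 2^{-n}$.

Our approach comes from the work of Eiben, Fomin, Panolan and Simonov on gerrymandering \cite{EFPS}. Their algorithm, which builds on Marx and Pilipczuk \cite{MP}, separates the planar map of districts of an unknown solution. For each district on the separator it guesses an additive summary, namely the vote counts. Their lower bound places an instance of Marx's \textsc{Grid Tiling} \cite{Marx} in a rigid coarse layout and stores its data in small displacements.

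We carry both ideas over to Steiner trees. The additive summary becomes a sum of rotated terminals, which takes $\Oh(L)$ bits. The districts become connected pieces of size $L$ grown around the optimal tree, so that a district takes $\Oh(L)$ bits as well. A separator has $\Oh(\sqrt{n/L})$ districts, and this gives the exponent $\sqrt{nL}$. In the lower bound, each tile is a piece of the tree with $\Oh(L)$ terminals that checks one $L$-bit equation.

\paragraph{Related work}
The basic geometry of Steiner trees is due to Melzak \cite{Melzak} and to Gilbert and Pollak \cite{GP}. The closest earlier hardness result is by Rubinstein, Thomas and Wormald \cite{RTW}, who reduced \textsc{Subset Sum} to instances with terminals on two parallel lines. The idea of testing an equation through the tilt of a full Steiner tree is theirs, and the end $L=\Theta(n)$ of Theorem~\ref{thm:lower} is close to what their reduction gives. Our construction lets many such trees share variables in a grid, and the other bit lengths depend on this. For moderate precision, the approximation schemes of Arora \cite{Arora} and of Kisfaludi-Bak, Nederlof and W\k{e}grzycki \cite{KNW} are faster than our algorithm. The latter has dependence $2^{\Oh(1/\varepsilon)}$ on $\varepsilon$ in the plane.

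\section{Preliminaries}

We identify the plane with $\mathbb C$, write $\I$ for the imaginary unit, and put $\ip ab=\re(\bar ab)$. The length of a union of curves $Z$ is $|Z|$.

\subsection{Steiner minimal trees}

Let $P$ be a set of $n\ge2$ terminals. A shortest connected union of curves containing $P$ is a \emph{Steiner minimal tree}. We use the following standard facts \cite{GP}. Such a tree $T$ is a plane straight-line tree inside the convex hull of $P$, with maximum degree at most three. It has at most $n-2$ vertices outside $P$, the \emph{Steiner points}, and at each of them three edges meet at angles of $120^\circ$. Every edge on the path between two terminals $p,q$ has length at most $|p-q|$. Splitting $T$ at its terminals gives its \emph{full components}.

\begin{lemma}\label{lem:disk}
If an open disk $D$ of radius $r$ contains at most one terminal, then the concentric closed disk of radius $r/2$ meets at most $27$ edges of $T$.
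\end{lemma}
\begin{proof}
We can replace $T\cap D$ by the boundary circle and a segment from the circle to the terminal, if there is one. Hence $|T\cap D|\le(2\pi+1)r<7.5r$. This length is at least the integral over $\rho\in(r/2,r)$ of the number of points of $T$ on the concentric circle of radius $\rho$. So some such circle avoids the vertices and crosses $T$ transversally in at most $14$ points. Inside it, $T$ is a forest on these points, at most one terminal, and Steiner points of degree three. The forest has at most $15$ leaves, hence at most $13$ Steiner points and $27$ edges.
\end{proof}

\subsection{Forces}

The next lemma is the inequality form of Maxwell's formula for the length of a Steiner tree \cite{GP}.

\begin{lemma}\label{lem:force}
Let $Z$ be a polygonal tree with the points $p_1,\dots,p_m$ among its vertices, and let $f_1,\dots,f_m\in\mathbb C$ have sum zero. Suppose that for every edge, the sum of the $f_j$ with $p_j$ on one side of the edge has modulus at most $1$. Then $|Z|\ge\sum_j\ip{f_j}{p_j}$.
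\end{lemma}
\begin{proof}
For an edge $ab$, let $F_{ab}$ be the sum of the $f_j$ on the side of $b$. Then $\sum_j\ip{f_j}{p_j}=\sum_{ab}\ip{F_{ab}}{b-a}\le|Z|$.
\end{proof}

We call $f_j$ the \emph{force} at $p_j$. For $m\le3$, the condition on edges holds whenever all forces have modulus at most $1$.

\section{Hardness}

We reduce from a variant of \textsc{Grid Tiling} in which each tile is described by an equation.

\begin{definition}[\tiling]
The input consists of integers $R\ge2$ and $\ell\ge1$ and the following data.
\begin{itemize}
\item Each edge of the $R\times R$ grid graph carries $\ell$ Boolean variables.
\item Each vertex, called a \emph{tile}, carries one linear equation with integer coefficients in the variables of its edges.
\end{itemize}
The question is whether the equations have a common $0/1$ solution.
\end{definition}

Under ETH, \textsc{1-in-3-SAT} with at most $N$ variables and $N$ clauses cannot be solved in time $2^{o(N)}$, since the standard reduction from 3-SAT is linear \cite{Schaefer}.

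\begin{lemma}\label{lem:tiling}
Given such a formula and an integer $\lambda\ge1$, we can construct in time $(N\lambda)^{\Oh(1)}$ an equivalent instance of \tiling{} with $\ell=3\lambda$ and $R=\max(2,\lceil N/\lambda\rceil)$, in which all numbers have absolute value $2^{\Oh(\lambda)}$.
\end{lemma}
\begin{proof}
Divide the variables into $R$ groups of size at most $\lambda$, and do the same with the clauses. Each edge in row $r$ holds a copy of the $r$th group of variables. Each edge in column $s$ holds one variable for every literal occurrence in the $s$th group of clauses. Tile $(r,s)$ requires that:
\begin{itemize}
\item its row edges agree with each other, and so do its column edges;
\item the three occurrences in each clause of group $s$ sum to $1$;
\item each occurrence in group $s$ of a variable in group $r$ has the value of its literal.
\end{itemize}
These are $\Oh(\lambda)$ linear equations, and the whole system is equivalent to the formula. On $0/1$ inputs, the two sides of any equation differ by at most $2$. We may therefore multiply the $j$th equation of a tile by $3^j$ and add them up.
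\end{proof}

\paragraph{Overview of the Proof.}
We lay the instance out on a hexagonal lattice. Each tile becomes a zigzag path called a \emph{brick}, and the terminals force one full component to follow each brick. For each variable we put an isolated terminal between two bricks. The tree must attach it to exactly one of them, and this choice is the value of the variable.

An attachment shifts one edge of the brick sideways by a tiny amount, which encodes a coefficient. The length of the brick is then the modulus of a complex number $\Lambda$. The real parts of these numbers have the same total for all choices, while $\im\Lambda$ is proportional to the error in the equation of the tile. So the tree reaches a certain threshold exactly when all equations hold.

To exclude other trees, we place terminals densely along the lattice edges. A single terminal on an edge would split the full component, so we use pairs of terminals that the component passes without changing direction.

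\thmlower*
\begin{proof}
Fix an instance of \tiling{} produced by Lemma~\ref{lem:tiling}. We first construct terminals with real coordinates, and round them at the end.

\medskip\noindent\textbf{The gadget.}
For $q\in\mathbb C$ and $t\in\mathbb R$, let $J(q,t)$ consist of the points
\[
p_1=q-\tfrac{5\sqrt3}{2}t\I,\qquad p_2=q+|t|+\tfrac{\sqrt3}{2}t\I .
\]
They coincide if $t=0$.

\begin{claim}\label{cl:gadget}
Let $Z$ be a polygonal tree containing $J(q,t)$ and a point $X$, and let $\zeta$ satisfy $|\zeta|=1$ and $|\arg\zeta|\le10^\circ$.
\begin{enumerate}
\item[(a)] If $Z$ also contains $Y$, then $|Z|\ge\ip\zeta{Y-X+4|t|-2\sqrt3\,t\I}$.
\item[(b)] In any case, $|Z|\ge\ip\zeta{q+5|t|-\frac{3\sqrt3}2t\I-X}$.
\end{enumerate}
Suppose that $\zeta=1$, $\re X\le\re q-2|t|$ and, in (a), $\re Y\ge\re q+2|t|$. Then some tree attains (a) if $\im X=\im q-2\sqrt3\,t+o$ and $\im Y=\im q+o$ for some $|o|\le|t|/2$. Some tree attains (b) if $\im X=\im q-\frac{3\sqrt3}2t$.
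\end{claim}
\begin{proof}
By reflection we may assume $t\ge0$. Put $\omega=e^{\I\pi/3}$ and $d=p_2-p_1=t(1+3\sqrt3\,\I)$. Then
\[
\bar\omega^2d=t(4-2\sqrt3\,\I),\qquad \bar\omega d=t(5+\sqrt3\,\I)=\bar\omega^2d+d .
\]
For (a), apply Lemma~\ref{lem:force} with forces $-\zeta,\zeta,-\zeta f,\zeta f$ at $X,Y,p_1,p_2$. If no edge separates $\{X,p_2\}$ from $\{p_1,Y\}$, take $f=\omega^2$. This is allowed because $|1+\omega^2|=1$, and it gives (a). Otherwise no edge separates $\{X,p_1\}$ from $\{p_2,Y\}$, and we take $f=\omega$, using $|1-\omega|=1$. The resulting bound exceeds (a) by $\ip\zeta d$, which is nonnegative as $\arg(1+3\sqrt3\,\I)<80^\circ$. For (b), use the forces $-\zeta,\zeta\bar\omega,\zeta\omega$ at $X,p_1,p_2$.

To attain (a), put $S_1=p_1+(t+2o/\sqrt3)\omega^2$ and $S_2=S_1+4t\omega$. Then $p_2=S_2+(t-2o/\sqrt3)\omega^2$, and the segments $XS_1$ and $S_2Y$ are horizontal. The path $XS_1S_2Y$ with the edges $S_1p_1$ and $S_2p_2$ has length $\re(Y-X)+4t$. To attain (b), join $S=p_1+2t\omega^2$ to $X,p_1,p_2$. The first edge is horizontal, and the other two have lengths $2t$ and $4t$.
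\end{proof}

\noindent\textbf{The layout.}
Put $g=1000$, $G=100002$ and $w=\ell+1$. Take the regular hexagonal lattice with side $G$. Label its vertices by $(r,k)\in\mathbb Z^2$ so that $(r,k)$ is adjacent to $(r,k\pm1)$ and, when $r+k$ is even, to $(r+1,k)$. The \emph{brick} of tile $(r,s)$ is the path on the vertices $(r+s,k)$ with $2w(s-r)\le k<2w(s-r)+4w$. Bricks are disjoint, and the bricks of two neighbouring tiles are joined by exactly $w$ lattice edges. Let $M=4wR^2$ be the number of brick vertices.

Fix a spanning tree of the grid of tiles, and classify the lattice edges at brick vertices as follows.
\begin{itemize}
\item Edges inside a brick are \emph{rigid}.
\item Of the $w$ edges between neighbouring bricks, $\ell$ are \emph{switches}, one for each variable. The last is \emph{free} if the two tiles are adjacent in the spanning tree.
\item All other edges are \emph{idle}. Every brick has an idle edge at each end.
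\end{itemize}
The rigid and free edges form a spanning tree on the brick vertices.

An assignment gives each switch $e$ to one of its two bricks. We write $y_{b,e}=1$ if $e$ is given to brick $b$, and $y_{b,e}=0$ otherwise. Thus $y_{b,e}$ is the variable of $e$ for one brick and its negation for the other. Rewrite the equation of $b$ as $\sum_ea_{b,e}y_{b,e}=c_b$. Put
\[
A=1+\max_b\Big(|c_b|+\sum_e|a_{b,e}|\Big),\qquad \eta=c_0/M^2,\qquad \mu=\eta/(100A),
\]
where $c_0>0$ is a sufficiently small rational constant.

\medskip\noindent\textbf{The terminals.}
Each brick vertex $v$ has three \emph{arms}, one along each lattice edge. On the arm with unit direction $u$ we describe a point $x$ by its \emph{local coordinate} $\bar u(x-v)$, so the edge becomes the real interval $[0,G]$. The arm has length $h=(G-g)/2$ on a rigid or free edge, $h=G/2-2g$ on a switch, and $h=5$ on an idle edge. These numbers are odd. The \emph{sites} of the arm are $1,\dots,h$, except that a rigid arm has no site $h$.

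At site $k<h$ we place the pair $J(k+2\sqrt3\,\eta\I,\eta)$ if $k$ is odd, and $J(k,-\eta)$ if $k$ is even. At site $h$ we place the \emph{tip}.
\begin{itemize}
\item On a free or idle arm, the tip is the single terminal $h$. On one idle arm of each brick $b$, we move it to $h-\mu(c_b+3\sum_ea_{b,e})\I$.
\item On the arm of $b$ along a switch $e$, the tip is $J(h,t)$ with $t=-2\mu a_{b,e}/\sqrt3$.
\end{itemize}
All these terminals are within $5\eta$ of their sites. Finally, each switch $e$ has a terminal $z_e$ on the lattice edge. If its two tips have parameters $t$ and $t'$, the local coordinate of $z_e$ on the first arm is $\rho=(G+|t|-|t'|)/2$. There are $\Oh(M)$ terminals in total.

\medskip\noindent\textbf{The threshold.}
Given an assignment, associate a number $E$ with each arm that is not rigid. For a free or idle arm, $E$ is the local coordinate of its tip. For a switch arm,
\[
E=\begin{cases}h+5|t|-\frac{3\sqrt3}2t\I&\text{if }y_{b,e}=0,\\[2pt] \rho+4|t|-2\sqrt3\,t\I&\text{if }y_{b,e}=1.\end{cases}
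\]
In both cases $\im E=\mu a_{b,e}(3+y_{b,e})$. Define
\[
\Lambda_b=(4w-1)G+\sum_{\text{arms of }b}4\eta(h-1)+\sum_{\text{non-rigid arms of }b}E .
\]
Then
\begin{equation}\label{eq:im}
\im\Lambda_b=\mu\Big(\sum_ea_{b,e}y_{b,e}-c_b\Big).
\end{equation}
Also $|\Lambda_b|=\Oh(\ell)$ and $|\arg\Lambda_b|\le10^\circ$. Giving a switch to a brick raises the real part of its $E$ by $\rho-|t|-h$, and this amount is the same on both arms of the switch. Hence the threshold
\[
\Theta=g(R^2-1)+\sum_b\re\Lambda_b
\]
does not depend on the assignment.

\paragraph{Correctness.}
We begin with satisfiable instances.

\begin{claim}\label{cl:yes}
If the equations have a solution, then some network of length $\Theta$ connects the terminals.
\end{claim}
\begin{proof}
We choose a real \emph{offset} $o$ for every arm. A non-rigid arm gets $o=\im E$. The two arms of a rigid edge get opposite offsets, and the three offsets at each vertex must sum to zero. Working along a brick determines the offsets one after another, and the condition at its last vertex holds because $\im\Lambda_b=0$. Every offset has absolute value at most $7\mu A<\eta/2$.

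On each arm, take the line of points whose local coordinate has imaginary part $o$. The three directions at a vertex $v$ sum to zero, and so do the offsets. Hence the three lines meet in a point within $\eta$ of $v$. Start there and follow each arm, passing the pairs at sites $1,\dots,h-1$ by the trees that attain Claim~\ref{cl:gadget}(a). Their sideways shifts alternate between $2\sqrt3\,\eta$ and $-2\sqrt3\,\eta$, so we return to the line with offset $o$.

The two arms of a rigid edge are now on the same line, and we join them. A free or idle arm runs into its tip. A switch arm with $y_{b,e}=0$ ends with the tree that attains (b). If $y_{b,e}=1$, it continues to $z_e$ by the tree that attains (a).

The three local coordinates of a starting point sum to zero. Therefore the part built for brick $b$ has length $\re\Lambda_b$. Joining the two tips of each free edge adds $g(R^2-1)$ and connects the bricks.
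\end{proof}

For the converse, let $T$ be a Steiner minimal tree. The \emph{cluster} of a brick vertex is the set of terminals on its three arms, and each $z_e$ is a cluster by itself. For a cluster $C$, let $T_C$ be the smallest subtree of $T$ containing $C$. A \emph{connector} is the closure of a component of $T\setminus\bigcup_CT_C$.

\begin{claim}\label{cl:coarse}
The trees $T_C$ are disjoint, and every connector is a path joining two of them. There is one connector for each rigid or free edge, joining the clusters of its ends. There is one for each switch $e$, joining $z_e$ to the cluster of one end of $e$. There are no others.
\end{claim}
\begin{proof}
The terminals of a cluster are connected by steps of length at most $2$. For each step, the corresponding path of $T$ has edges of length at most $2$. Every point of this path has a terminal at distance less than $130$. Otherwise the path would have more than $27$ edges meeting the disk of radius $65$ around the point, contrary to Lemma~\ref{lem:disk}. Distinct clusters are at distance at least $g-1$, so their open $130$-neighbourhoods are disjoint. Hence $T_C$ lies in the neighbourhood of $C$.

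A rigid or free edge provides a \emph{short link}, a segment of length at most $g+3$ between its two clusters. A switch $e$ provides two \emph{long links}, of length at most $2g+1$, from $z_e$ to the clusters of its ends. The links connect all clusters, and the short links connect all clusters of brick vertices. Suppose a connector is attached at $m$ points. These lie in distinct trees $T_C$, and we can replace the connector by $m-1$ links. So its length is at most $(m-1)(2g+1)$.

Call two clusters \emph{far} if their neighbourhoods are at distance at least $G/2$. Two clusters are at distance at least $\sqrt3G/2-1$, and so are far, unless they belong to one rigid edge, free edge or switch. The lattice has no triangles. Thus three clusters without a far pair are the three clusters of a switch, and any four clusters contain a far pair.

Suppose $m\ge4$, and walk around the connector, using each edge twice. Any four consecutive attachment points span length at least $G/2$ of the walk. Summing over the $m$ cyclic shifts shows that the connector has length at least $mG/12$, which is too much. If $m=3$ and there is a far pair, the length is at least $G/2$, again too much. If $m=3$ and the clusters belong to a switch, the length is at least $4g-261$. In this case one long link and one short link restore connectivity at cost at most $3g+4$, which is less.

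Hence every connector is a path of length at most $2g+1$, and it joins two clusters that have a link. If $z_e$ had two connectors, each would have length at least $2g-131$. Deleting one would leave a cluster of a brick vertex on both sides, and a short link would reconnect them more cheaply. So each $z_e$ has exactly one connector. The other connectors form a spanning tree on the brick vertices, and it must be the tree of rigid and free edges.
\end{proof}

Claim~\ref{cl:coarse} defines an assignment: give $e$ to the brick to which $z_e$ is connected. Cut $T$ at an interior point of the connector of each rigid or free edge. This leaves one tree $T^v$ for each brick vertex $v$. Define the \emph{end} of an arm of $v$ to be the cut point if the edge is rigid or free, the terminal $z_e$ if the edge is a switch given to this brick, and a terminal of the tip otherwise.

\begin{claim}\label{cl:fine}
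For each arm of $v$, with sites $1,\dots,k$ and end $X_{k+1}$, there are points $X_1,\dots,X_k$ of $T^v$ such that cutting at all these points splits $T^v$ into the following trees. One tree contains the points $X_1$ of the three arms. For each arm and each site $j$, one tree contains $X_j$, $X_{j+1}$ and the terminals at site $j$.
\end{claim}
\begin{proof}
Let $u_1,u_2,u_3$ be the directions of the arms of $v$, and let $e_1,e_2,e_3$ be their ends. The smallest subtree $\Sigma_v$ of $T^v$ containing the ends consists of three paths $\pi_1,\pi_2,\pi_3$, possibly trivial, from a common point $x_v$. Since $u_1+u_2+u_3=0$,
\[
|\Sigma_v|=\sum_j|\pi_j|\ge\sum_j\ip{u_j}{e_j-x_v}=\sum_j\ip{u_j}{e_j-v}.
\]
Sum the right side over $v$. A rigid or free edge contributes $G$. Up to an error $\Oh(\eta)$, a switch contributes $G-2g$ and an idle arm contributes $5$. Let $\Theta_0=\Oh(M)$ be the total without the errors.

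There is a network of length $\Theta_0+\Oh(M\eta)$. To obtain it, draw the arms, the rigid and free edges, and one half of each switch, and join each terminal to this drawing by a segment of length $\Oh(\eta)$. It follows that for some $\sigma=\Oh(M\eta)$, each $T^v\setminus\Sigma_v$ has length at most $\sigma$ and each $\pi_j$ satisfies $|\pi_j|-\ip{u_j}{e_j-x_v}\le\sigma$.

The last inequality also holds for the initial subpaths of $\pi_j$. Therefore the point of $\pi_j$ at arc length $s$ is within $\sqrt{2s\sigma}$ of $x_v+su_j$. As $s=\Oh(M)$ and $c_0$ is small, this distance is at most $1/100$. Each terminal of the cluster is attached to $\Sigma_v$ at a point within $\sigma+5\eta\le1/100$ of its site. So every site is within $1/50$ of one of the three lines $x_v+\mathbb Ru_j$.

The arm with direction $u_j$ has at least three sites, and each of the two other lines can be this close to at most one of them. Hence one of these sites, and therefore $v$, is within $1/50$ of $x_v+\mathbb Ru_j$. This holds for all three directions, so $|x_v-v|\le1/25$. Consequently, a terminal at site $s$ of arm $j$ is attached to $\pi_j$ at an arc length strictly between $s-1/2$ and $s+1/2$. We take $X_s$ at arc length $s-1/2$.
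\end{proof}

We now bound each tree of Claim~\ref{cl:fine} from below. For brick $b$ put $\zeta=\Lambda_b/|\Lambda_b|$, and use local coordinates on each arm.
\begin{itemize}
\item For the central tree at $v$, Lemma~\ref{lem:force} with the forces $\zeta u_1,\zeta u_2,\zeta u_3$ gives the sum of $\ip\zeta{X_1}$ over the three arms.
\item The trees at sites $1,\dots,h-1$ of an arm have total length at least $\ip\zeta{X_h-X_1+4\eta(h-1)}$. This follows from Claim~\ref{cl:gadget}(a), because the imaginary terms cancel in pairs.
\item The tree at the tip of an idle or switch arm has length at least $\ip\zeta{E-X_h}$. This is immediate for an idle arm and follows from Claim~\ref{cl:gadget} for a switch arm.
\item At the tip of a free arm, use the forces $-\zeta,\zeta-1,1$ at $X_h$, the tip and $X_{h+1}$. They give $\ip\zeta{E-X_h}+\re(X_{h+1}-h)$.
\end{itemize}
The two local coordinates of the cut point of a rigid or free edge sum to $G$. Adding all the bounds, we obtain
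\[
|T|\ge g(R^2-1)+\sum_b|\Lambda_b| .
\]
If the equations have no solution, then $|\im\Lambda_b|\ge\mu$ for some $b$, by \eqref{eq:im}. In that case $|\Lambda_b|-\re\Lambda_b\ge\mu^2/(2|\Lambda_b|)$. Hence $|T|\ge\Theta+\gamma$ for a computable $\gamma=2^{-\Oh(\ell)}M^{-\Oh(1)}$.

\medskip\noindent\textbf{The parameters.}
Let $n_0=\Oh(M)$ be the number of terminals. Scale the construction by $\lceil10n_0/\gamma\rceil$, translate it into the positive quadrant, and move each terminal by at most $1$ to an integer point. Scaling makes the gap at least $10n_0$, and rounding changes the optimum by at most $n_0$. Thus an estimate with additive error $1$ decides the formula. The instance has $\Oh(N^2/\lambda+\lambda)$ terminals and $\Oh(\lambda+\log M)$-bit coordinates, and it is computed in polynomial time.

Choose a large constant $C_1$, and then larger constants $C_2$ and $c$. Let $n$ be the least power of two with $nL(n)\ge C_2N^2$, and put $\lambda=\lfloor L(n)/C_1\rfloor$. For large $N$ we have $nL(n)\le4C_2N^2$, $N^2/\lambda\le2C_1n/C_2$ and $\lambda\le n/C_1$. So the instance has at most $n$ terminals and at most $L(n)$ bits per coordinate. An algorithm as in the statement would solve \textsc{1-in-3-SAT} in time $2^{o(N)}$.
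\end{proof}

\section{Algorithm}

The algorithm assembles the tree from parts that meet the rest in few vertices. We have to guess these vertices and the set of terminals in each part. The first lemma, a consequence of Melzak's construction \cite{Melzak}, shows that a vertex can be guessed with $\Oh(L)$ bits. Throughout this section we use that $n\le4^L$, since the terminals are distinct.

\begin{lemma}\label{lem:cand}
In time $2^{\Oh(L)}$ we can list a set $Q\supseteq P$ of $2^{\Oh(L)}$ points that contains the vertices of every Steiner minimal tree. Their coordinates lie in $\mathbb Q(\sqrt3)$ and have $\Oh(L)$ bits.
\end{lemma}
\begin{proof}
In a full component, all edge directions have the form $\zeta w$, where $|\zeta|=1$ is fixed and $w^6=1$. Let $\zeta w_p$ be the direction of the edge entering the terminal $p$, and put $S=\sum_p\bar w_pp$. Take an interior point $x$ of an edge, directed with direction $\zeta w$. Let $S'$ be the same sum restricted to the terminals ahead of $x$.

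Orient the subtree ahead of $x$ away from $x$. An edge from $a$ to $b$ with unit direction $d$ has length $\bar d(b-a)$. At a Steiner point, the incoming direction is the sum of the two outgoing directions, so these points cancel when we add the lengths. The subtree therefore has length $\bar\zeta(S'-\bar wx)$. Adding the identity for the other side of $x$ shows that the component has length $\bar\zeta S$. Hence $\zeta=S/|S|$, and the edge lies on the line
\[
\{x:\im(\bar S(S'-\bar wx))=0\}.
\]
Both $S$ and $S'$ have the form $\alpha_1+\alpha_2e^{\I\pi/3}$, where $\alpha_1,\alpha_2$ are Gaussian integers with coordinates of absolute value at most $n2^L$. So there are $2^{\Oh(L)}$ possible lines. Let $Q$ consist of $P$ and the intersection points of nonparallel pairs of these lines.
\end{proof}

To describe sets of terminals, we use a map that depends only on $P$. The following statement is part of the conforming subdivision theorem of Hershberger and Suri.

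\begin{lemma}[\cite{HS}]\label{lem:HS}
Given $n$ points $P$, one can compute in polynomial time a subdivision of a square containing $P$ into $\Oh(n)$ closed cells with the following properties.
\begin{itemize}
\item Each cell is an axis-parallel square or square annulus, bounded by $\Oh(1)$ edges.
\item Each cell contains at most one point of $P$, and each point of $P$ lies in the interior of a square cell.
\item For every internal edge $e$, at most one point of $P$ is at distance less than $|e|$ from $e$.
\end{itemize}
\end{lemma}

Add a segment from each terminal to a corner of its cell. In each annulus, add a horizontal segment from the inner boundary to the outer boundary. This gives a connected plane graph $\Gamma$ of bounded degree, with $\Oh(n)$ edges and with $P\subseteq V(\Gamma)$. Each cell contains $\Oh(1)$ edges of $\Gamma$ and touches $\Oh(1)$ other cells.

\begin{lemma}\label{lem:overlay}
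For every Steiner minimal tree $T$, the union $\Gamma\cup T$ is a connected plane graph $H$ of bounded degree with $\Oh(n)$ vertices.
\end{lemma}
\begin{proof}
The tree avoids the outer boundary of the square. For an internal edge $e$ of the subdivision, apply Lemma~\ref{lem:disk} to the disk of radius $|e|$ around the midpoint of $e$. It shows that $e$ meets $\Oh(1)$ edges of $T$. So $\Oh(1)$ edges of $T$ meet the boundary of any cell. Inside the cell, all vertices of $T$ except at most one have degree three. Since $T$ is acyclic, only $\Oh(1)$ of its edges meet the cell at all. Thus every edge of $\Gamma$ meets $\Oh(1)$ edges of $T$, and each such meeting creates at most two vertices. Both graphs are connected and have bounded degree, and they share the terminals.
\end{proof}

\thmupper*
\begin{proof}
Put $k=\lceil\sqrt{n/L}\rceil$, and let $\kappa$ be a sufficiently large constant. A \emph{patch} is a set of at most $\kappa L$ cells whose union is connected. Call $W\subseteq V(\Gamma)$ \emph{simple} if there are at most $\kappa k$ patches whose cells contain every edge of $\Gamma$ with exactly one end in $W$. Let
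\[
\mathcal Y=\{W\cap P: W\text{ is simple}\}.
\]

\begin{definition}[State]
A state is a triple $(Y,B,\pi)$, where $Y\in\mathcal Y$, the set $B\subseteq Q$ has at most $\kappa k$ points, and $\pi$ is a partition of $B$. A \emph{realization} of the state is a graph on $Q$ in which each class of $\pi$ lies in one component and each terminal of $Y$ is connected to a point of $B$. Its cost is the total length of its edges.
\end{definition}

The algorithm is a dynamic program in the style of Dreyfus and Wagner \cite{DW}. It stores the cheapest realization found so far for each state. Initially, the graph without edges is stored for the empty state and for the states $(\{q\}\cap P,\{q\},\{\{q\}\})$ with $q\in Q$.

\medskip\noindent\textbf{The merging step.}
Take two states $(Y_1,B_1,\pi_1)$ and $(Y_2,B_2,\pi_2)$ with stored realizations, and a forest $F$ on $B_1\cup B_2$. Let $\pi^*$ be the finest partition of $B_1\cup B_2$ that keeps together every class of $\pi_1$, every class of $\pi_2$, and the ends of every edge of $F$. Choose $B\subseteq B_1\cup B_2$ that meets every class of $\pi^*$. If $(Y_1\cup Y_2,B,\pi^*|_B)$ is a state, then $F$ and the two realizations together realize it. We store their union if it is cheaper than the current entry.

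A round tries all such merges. After $\kappa n$ rounds we output the realization of $(P,\{p_0\},\{\{p_0\}\})$, where $p_0$ is a fixed terminal.

\medskip\noindent\textbf{The correctness.}
Any realization of the final state connects $P$. We must show that the algorithm finds one of cost at most $|T|$, where $T$ is a Steiner minimal tree. Let $H$ be the graph of Lemma~\ref{lem:overlay}, and let $\Delta\ge3$ be a constant bound on its degrees. A subdivision of $T$ is a subtree of $H$. Extend it to a spanning tree $T^+$ of $H$. The first claim is a standard partition of trees, in the manner of Frederickson \cite{Fred}.

\begin{claim}\label{cl:districts}
The vertices of $T^+$ can be partitioned into $\Oh(k^2)$ subtrees, called \emph{districts}, each with at most $L$ vertices and with at most $\Delta$ edges of $T^+$ leaving it.
\end{claim}
\begin{proof}
A tree of bounded degree with more than one vertex has an edge with a constant fraction of the vertices on each side. Cut such edges while some subtree has more than $L$ vertices. This produces $\Oh(n/L+1)=\Oh(k^2)$ subtrees.

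Now consider a subtree with $b>\Delta$ outgoing edges. It has an internal edge with at least two of them on each side. Indeed, otherwise direct every internal edge towards the side with more outgoing edges. At a sink, each incident edge of $T^+$ accounts for at most one outgoing edge, which gives $b\le\Delta$. Cutting an edge with two on each side produces subtrees with $b_1,b_2\ge3$ outgoing edges, where $(b_1-2)+(b_2-2)=b-2$. Repeating this splits the subtree into at most $b-2$ parts. The sum of $b$ over the original subtrees is $\Oh(k^2)$.
\end{proof}

\begin{claim}\label{cl:hierarchy}
The set $V(H)$ can be split in two recursively, down to singletons, so that every set $U$ that occurs has $U\cap P\in\mathcal Y$ and is left by $\Oh(k)$ edges of $T^+$.
\end{claim}
\begin{proof}
Contracting the districts in $H$ gives a planar graph with $\Oh(k^2)$ vertices. Order them using the planar separator theorem \cite{LT}: first a balanced separator, and then each of its two sides, ordered recursively. In any prefix of this order, a district with a neighbour outside the prefix belongs to a separator on the current branch of the recursion. The sizes of these separators are bounded by a geometric series, so there are $\Oh(k)$ such districts.

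Split each prefix into its last district and the preceding prefix. To split a district, root it and detach the subtrees of the children of the root one at a time, continuing recursively in each subtree.

If $U$ is a prefix, every edge of $H$ leaving $U$ starts in one of $\Oh(k)$ districts. By Claim~\ref{cl:districts}, only $\Oh(k)$ of these edges belong to $T^+$. If $U$ lies in one district, every edge leaving $U$ starts in that district, and at most $2\Delta$ of these edges belong to $T^+$.

In both cases, an edge of $\Gamma$ with exactly one end in $U$ contains an edge of $H$ that leaves $U$. It therefore meets one of $\Oh(k)$ districts. A district is connected and has at most $L$ vertices, and each of its vertices and edges meets $\Oh(1)$ cells. So the cells that meet a district form a patch. Hence $U\cap V(\Gamma)$ is simple.
\end{proof}

For a set $U$ from Claim~\ref{cl:hierarchy}, let $T[U]$ be the forest induced by the original, unsubdivided tree $T$ on its vertices in $U$. Let $B_U$ consist of the vertices of $T[U]$ that have a neighbour in $T$ outside $U$, together with $p_0$ if $p_0\in U$. Let $\pi_U$ partition $B_U$ by the components of $T[U]$.

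Every edge of $T$ with exactly one end in $U$ contains an edge of $T^+$ leaving $U$. Thus $|B_U|=\Oh(k)$, and $B_U\subseteq Q$ by Lemma~\ref{lem:cand}. So $(U\cap P,B_U,\pi_U)$ is a state. Every component of $T[U]$ meets $B_U$, since it either has a neighbour outside $U$ or is all of $T$.

We show by induction that this state receives a realization of cost at most $|T[U]|$. For singletons this holds initially. Suppose $U$ splits into $U_1$ and $U_2$, and let $F$ consist of the edges of $T$ between them. The ends of these edges, and all points of $B_U$, lie in $B_{U_1}\cup B_{U_2}$. The classes of $\pi^*$ correspond to the components of $T[U]$, so $B_U$ meets all of them. The merge with $F$ and $B=B_U$ therefore produces the state of $U$, at cost at most
\[
|T[U_1]|+|T[U_2]|+|F|=|T[U]|.
\]
The recursion has depth $\Oh(n)$, and the state of $V(H)$ is the final state. So the output has cost at most $|T|$ and is optimal.

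\medskip\noindent\textbf{Running time analysis.}
Every cell touches $\Oh(1)$ others, and a patch is the set of cells visited by a walk of length at most $2\kappa L$. Hence there are $n2^{\Oh(L)}=2^{\Oh(L)}$ patches. To list the simple sets, choose at most $\kappa k$ patches and a subset of the $\Oh(kL)$ edges in their cells. Since $\Gamma$ is connected, at most two vertex sets have this subset as their edge cut. Thus $\mathcal Y$ has size $2^{\Oh(kL)}$ and can be listed in that time.

There are $|Q|^{\Oh(k)}=2^{\Oh(kL)}$ choices of $B$. The number of choices for a partition, or for the forest in a merge, is $(k+1)^{\Oh(k)}=2^{\Oh(kL)}$. The total running time is therefore
\[
2^{\Oh(kL)}=2^{\Oh(\sqrt{nL}+L)}.
\]

On a Turing machine, replace each distance in $Q$ by a rational upper bound with error at most $2^{-\beta}/(2n)$. The argument above shows that the output has rounded cost at most that of $T$. As $T$ has fewer than $2n$ edges, the true length of the output is at most $|T|+2^{-\beta}$.
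\end{proof}

\section{Concluding Remarks}

We have shown that under ETH the complexity of \est{} in the plane is $2^{\Theta(\sqrt{nL})}$, from logarithmic to linear bit length. Our algorithm is exact on a real RAM. Comparing lengths exactly on a Turing machine involves sums of square roots, and we do not address that problem.

Several questions remain. The algorithm uses exponential space, and we do not know whether polynomial space suffices for the same running time. Theorem~\ref{thm:lower} needs $L\ge c\log n$ for a large constant $c$, so very dense subsets of a grid may be easier. Finally, Lemma~\ref{lem:cand} relies on the edges of a full component having only three directions. This fails in dimension three, and it would be interesting to find the right trade-off between $n$ and $L$ there.

\end{document}
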